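# Sharpness of the phase transition for ferromagnets in quenched random environments

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the random-cluster model with $q\ge1$ in an i.i.d. site and bond environment on $\mathbb Z^d$ has exponentially decaying disorder-averaged connectivities throughout its subcritical phase. Thus diluted and random-bond Ising and Potts ferromagnets have no intermediate phase, in any dimension and for any strength of disorder. In the whole Griffiths phase, the Ising pressure is $C^\infty$, and the Papangelou intensity of the joint environment–spin measure is exponentially local on average. In two dimensions we obtain the equality of thresholds conjectured by Wouts. We also prove sharpness for the Widom–Rowlinson model on a diluted lattice. The proofs rest on a new structure theorem for rare events in product spaces.

## 1. Introduction and results

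Jahnel, Külske and Zass [JKZ] showed that the joint law of a random environment and a Widom–Rowlinson model on it need not be quasilocal. As in the diluted Ising model [EMSS], the cause is rare ordered regions, which also produce Griffiths singularities [Gr].

Behind these results lies a basic question. Do rare regions remain harmless on average all the way to the critical point, or is there an intermediate phase with neither long-range order nor exponential decay? For the subcritical lattice environments of [JKZ] the answer is immediate. When the environment percolates, this is the problem of sharpness for quenched disordered systems.

### The main theorem

Fix $d\ge2$ and a real $q\ge1$. On a finite graph with edge weights $v_e\in[0,\infty]$, the random-cluster measure gives a set $\omega$ of open edges probability proportional to $q^{k(\omega)}\prod_{e\in\omega}v_e$, where $k$ counts clusters. Edges of weight $0$ are always closed, and edges of weight $\infty$ are always open. *Wiring* a set of vertices means identifying them when computing $k$.

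Let $\Lambda_n=\{-n,\dots,n\}^d$ and $\partial\Lambda_n=\Lambda_n\setminus\Lambda_{n-1}$. Write $\phi_{n,v}$ for the measure on $\Lambda_n$ with $\partial\Lambda_n$ wired.

The environment has law $\mathbb P$ and consists of two independent families:

- i.i.d. Bernoulli variables $\eta_x$ with parameter $\rho\in(0,1]$;
- i.i.d. variables $K_e\in[0,\infty]$ with $\mathbb P(0<K_e<\infty)>0$.

Put $w_{xy}=\eta_x\eta_yK_{xy}$, with $0\cdot\infty=0$. For $t\in\mathbb R$ define
$$\theta_n(t)=\mathbb E\,\phi_{n,e^tw}(0\leftrightarrow\partial\Lambda_n),\qquad \theta(t)=\lim_{n\to\infty}\theta_n(t).$$
The limit is decreasing. It equals the averaged probability that $0$ lies in an infinite cluster under the wired infinite-volume measure.

**Theorem 1.** *If $\theta(t_0)=0$, then for every $t<t_0$ there are $c,C>0$ such that*
$$\theta_n(t)\le Ce^{-cn}\qquad\text{for all }n\ge1.\tag{1}$$

### Ising and Potts models

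Let $J_{xy}=\eta_x\eta_y\xi_{xy}$, where the $\xi_e\in[0,\infty)$ are i.i.d., independent of $\eta$, and not almost surely zero. For integer $q\ge2$, the weights $e^{\beta J_e}-1$ represent the Potts model with Boltzmann factor $\exp(\beta\sum J_{xy}1_{\sigma_x=\sigma_y})$. Let $\beta_c\in(0,\infty]$ be the percolation threshold for these weights. For integer $q\ge2$ it is the threshold for spontaneous magnetization.

To discuss locality, identify $\eta$ with its set of present sites. For a site-diluted model and finite $\eta$, let $Z_\eta$ be the partition function on $\eta$, and put
$$R(\eta)=Z_{\eta\cup\{0\}}/Z_{\eta\setminus\{0\}}.$$
This ratio is bounded away from $0$ and $\infty$. The Papangelou intensity of the joint measure is a local function divided by $R$; see [JKZ, §2]. For arbitrary $\eta$, set
$$\operatorname{osc}_n(\eta)=\sup\{|R(\eta')-R(\eta'')|:\ \eta',\eta''\text{ finite and equal to }\eta\text{ on }\Lambda_n\}.$$
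Non-quasilocality in [EMSS, JKZ] comes from exceptional $\eta$ for which this does not tend to zero.

**Corollary 2.**

*(a) For every $\beta<\beta_c$, the bound (1) holds for the weights $e^{\beta J_e}-1$. In particular, averaged Potts correlations decay exponentially and the averaged susceptibility is finite.*

*(b) For the Ising model with bounded couplings, the quenched pressure is a $C^\infty$ function of $\beta$ and the external field $h$ on $(0,\beta_c)\times\mathbb R$.*

*(c) For the site-diluted Ising and Potts models and every $\beta<\beta_c$, we have $\mathbb E\operatorname{osc}_n\le Ce^{-cn}$.*

*(d) Let $d=2$ and $\rho=1$, with bounded couplings. For every $\beta>\beta_c$, the bound (1) holds for the dual weights $q/(e^{\beta J_e}-1)$. Moreover, the averaged probability of crossing an $N\times\lceil\sqrt N\rceil$ rectangle lengthwise, with free boundary conditions, is bounded away from zero. If the weights and the dual weights have the same law at $\beta_{\rm sd}$, then $\beta_c=\beta_{\rm sd}$.*

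By (b), Griffiths singularities are infinitely differentiable in the entire paramagnetic phase. The crossing statement in (d) is the planar slab condition of Wouts [W], who conjectured that its threshold is $\beta_c$.

### The Widom–Rowlinson model

Let $0<\rho<1$. Each site of $\eta\cap\Lambda_n$ carries a spin $+$, $0$ or $-$, with activities $\lambda_+,1,\lambda_-$. All sites outside $\Lambda_n$ are $+$, and neighbouring spins $+$ and $-$ are forbidden. Let $\vartheta_n$ be the averaged probability that a path of $+$ sites joins $0$ to $\partial\Lambda_n$. Set
$$\lambda_c(\lambda_-)=\inf\{\lambda_+:\ \lim_n\vartheta_n>0\}.$$

**Theorem 3.** *If $\lambda_+<\lambda_c(\lambda_-)$, then $\vartheta_n\le Ce^{-cn}$. In the symmetric model $\lambda_+=\lambda_-=\lambda$:*

- *if $\lambda<\lambda_c(\lambda)$, then $\mathbb E\operatorname{osc}_n\le Ce^{-cn}$;*
- *if $\lambda>\lambda_c(\lambda)$, then almost every environment admits more than one Gibbs measure.*

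### Previous results

Without disorder, sharpness is due to Menshikov [M] and Aizenman–Barsky [AB] for percolation, to Aizenman–Barsky–Fernández [ABF] for the Ising model, and to Duminil-Copin–Raoufi–Tassion [DRT] for all $q\ge1$. Dereudre and Houdebert [DH] treated the continuum Widom–Rowlinson model. Recent extensions to other homogeneous spin systems include [PV, EHL].

These proofs do not transfer directly to quenched disorder with $q>1$. The quenched measure is not translation invariant, and the averaged measure does not satisfy the DLR equations [W].

To our knowledge, for general disorder exponential decay was known only in part of the paramagnetic phase. It follows in the regions reached by comparison with the pure model or with Bernoulli percolation [ACCN]. Von Dreifus, Klein and Perez [DKP] proved exponential decay and infinite differentiability at high temperature or in a strong field. Alexander, Cesi, Chayes, Maes and Martinelli [ACCMM] proved exponential mixing in a portion of the Griffiths phase. In the plane, Chayes and Shtengel [CS] established critical behaviour at self-dual points, and [O] treats the critical Ising model with weak disorder.

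### The method

The main new tool concerns arbitrary events, with no monotonicity or symmetry assumption.

**Theorem 4.** *Let $I$ be finite, $L>0$ and $0<\varepsilon,\delta\le\frac12$. Let $A\subset[0,1]^I$ be compact with volume at least $e^{-L}$. There is a deterministic set $F\subset I$ with*
$$|F|\le L\exp(C\varepsilon^{-6}\delta^{-3})$$
*such that, for $U$ uniform on $[0,1]^I$,*
$$E\,\min_{y\in A}\#\{i\notin F:\ |U_i-y_i|>\varepsilon\}\le\delta L.\tag{2}$$
*The constant $C$ is universal.*

With $F=\emptyset$, classical transport inequalities [T] give the bound $CL/\varepsilon^2$. The point of (2) is the arbitrarily small factor $\delta$, with $|F|$ still linear in $L$.

For bounded $L$, this is in the spirit of Friedgut's junta theorem [F]. For large $L$, it is a sprinkled analogue of the Kahn–Kalai conjecture [KK] that a rare monotone event with nearly minimal total influence is boosted by fixing $O(L)$ coordinates. We do not prove that conjecture itself.

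Theorem 4 yields an alternative. Either a small decrease of $t$ squares a small connection probability, or wiring a small deterministic set raises that probability enormously. An entropy argument excludes the second possibility. Iterating the first gives superpolynomial decay along a sequence of scales, and hence exponential decay.

We do not treat the supercritical phase for $d\ge3$ or the continuum environments of [JKZ]. We also do not determine where the curve $\lambda_c$ meets the diagonal.

## 2. Proof of Theorem 4

Let $\mathbb T=\mathbb R/2\mathbb Z$. The folding map $x\mapsto|x|$, for $x\in[-1,1)$, is $1$-Lipschitz and sends the uniform measure on $\mathbb T$ to that on $[0,1]$. It therefore suffices to prove the theorem for $A\subset\mathbb T^I$, with the distance on $\mathbb T$.

Unmarked integrals are with respect to the uniform probability measure on $\mathbb T^I$. For $f\ge0$, write $\operatorname{Ent}_\nu(f)=\nu(f\log f)-\nu(f)\log\nu(f)$, omitting $\nu$ when it is uniform. We use two classical facts.

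- **Logarithmic Sobolev inequality** ([EY] and tensorization). For $f\in H^1(\mathbb T^I)$, we have $\operatorname{Ent}(f^2)\le\frac12\int|\nabla f|^2$. The sharp constant is $2/\pi^2$.
- **Existence of minimizers** (Rothaus [R]). On a closed connected manifold, for smooth $V$, the functional $\int(|\nabla f|^2+Vf^2)-\operatorname{Ent}(f^2)$ attains its minimum over $\{f\in H^1:\int f^2=1\}$ at a smooth, strictly positive function.

Put $a=\varepsilon/5$ and $s=33/(a^2\delta)$.

**Step 1: a measure concentrated near $A$.** Mollify $\operatorname{dist}(\cdot,A)^2$, where the distance is Euclidean, to obtain a smooth $D\ge0$ with
$$|D-\operatorname{dist}(\cdot,A)^2|\le L/s,\qquad|\nabla D|^2\le4D.$$
The gradient inequality survives convolution by Jensen's inequality. Define
$$\mathcal Q(f)=\int\big(|\nabla f|^2+s^2Df^2\big)-\operatorname{Ent}(f^2).$$
Let $g>0$ be a normalized minimizer and put $\gamma=\mathcal Q(g)$. By homogeneity,
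$$\mathcal Q(f)\ge\gamma\int f^2\qquad\text{for all }f\in H^1.\tag{3}$$

To bound $\gamma$, take $f^2=e^{-sD}/Z$, where $Z=\int e^{-sD}\ge e^{-2L}$. Since $\operatorname{Ent}(f^2)\ge0$, we have $s\int Df^2\le2L$. Also $|\nabla f|^2\le s^2Df^2$. Hence $\gamma\le4sL$.

Let $\nu$ have density $g^2$, and put $u_i=\partial_i\log g$. The logarithmic Sobolev inequality gives $\frac12\sum_i\nu(u_i^2)+s^2\nu(D)\le\gamma$. Therefore
$$\sum_i\nu(u_i^2)\le8sL,\qquad\nu(D)\le4L/s.\tag{4}$$

**Step 2: large drifts occur mostly on a fixed set.** The Euler–Lagrange equation is
$$-\Delta g+s^2Dg-g\log g^2=\gamma g.$$
Differentiate in $x_i$, multiply by $\psi=\partial_ig$, and integrate:
$$\int\big(|\nabla\psi|^2+s^2D\psi^2-\gamma\psi^2\big)=\int\psi^2\log g^2+2\int\psi^2-s^2\int g\psi\,\partial_iD.$$
By (3), the left side is at least $\operatorname{Ent}(\psi^2)$. Since $\operatorname{Ent}(\psi^2)-\int\psi^2\log g^2=\operatorname{Ent}_\nu(u_i^2)$, we obtain
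$$\operatorname{Ent}_\nu(u_i^2)\le2\nu(u_i^2)+s^2\nu(|u_i\,\partial_iD|).$$
Sum over $i$ and use Cauchy–Schwarz and (4):
$$\sum_i\operatorname{Ent}_\nu(u_i^2)\le16sL+s^2(8sL)^{1/2}(16L/s)^{1/2}\le28s^2L.\tag{5}$$

Define
$$F=\{i:\ \nu(u_i^2)\ge a^2e^{-1-s^3}\}.$$
By (4), $|F|\le8sLa^{-2}e^{1+s^3}$, which is a bound of the required form.

Let $i\notin F$ and suppose $m_i=\nu(u_i^2)>0$. Then $\operatorname{Ent}_\nu(u_i^2)$ is the $\nu$-integral of the nonnegative function $u_i^2\log(u_i^2/m_i)-u_i^2+m_i$. On $\{|u_i|\ge a\}$ this function is at least $s^3u_i^2$. So (5) gives
$$\sum_{i\notin F}\nu\big(u_i^21_{|u_i|\ge a}\big)\le28L/s.\tag{6}$$

**Step 3: transport to the uniform measure.** We use the coordinatewise quantile coupling, as in [T]. Order $I$ and let $X\sim\nu$, with coordinates represented in $[-1,1)$. Let $r_i$ be the conditional density of $X_i$ given $X_{<i}$, relative to $dx/2$. The variables
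$$U_i=-1+\int_{-1}^{X_i}r_i(x)\,dx$$
are independent and uniform on $[-1,1)$.

Differentiating the marginal density gives $r_i'(X_i)/r_i(X_i)=2E[u_i(X)\mid X_{\le i}]$. The function $r_i$ is periodic and has mean one, so
$$|U_i-X_i|\le\sup|r_i-1|\le\tfrac12\int_{-1}^1|r_i'(x)|\,dx\le2E\big[|u_i(X)|\mid X_{<i}\big]\le2a+2b_i,$$
where $b_i=E[|u_i(X)|1_{|u_i(X)|\ge a}\mid X_{<i}]$. By (6) and Jensen's inequality, $\sum_{i\notin F}Eb_i^2\le28L/s$.

Let $Y\in A$ be a nearest point to $X$. By (4), $E\operatorname{dist}(X,Y)^2\le5L/s$. If $\operatorname{dist}(U_i,Y_i)>5a=\varepsilon$, then $b_i>a$ or $\operatorname{dist}(X_i,Y_i)>a$. The expected number of such $i\notin F$ is therefore at most $33L/(sa^2)=\delta L$. ∎

We use the theorem through the sprinkling argument of [ACCFR]. Let $W\subset I$ contain each index independently with probability $\varepsilon$, independently of $U$. A given set of $j$ indices lies in $W$ with probability $\varepsilon^j$. So (2) and Jensen's inequality give
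$$P\big(\exists y\in A:\ |U_i-y_i|\le\varepsilon\text{ for all }i\notin F\cup W\big)\ge\varepsilon^{\delta L}.\tag{7}$$

## 3. Comparison lemmas

We use the FKG inequality, the domain Markov property, and monotonicity in the weights and in the wiring. All hold for inhomogeneous random-cluster measures with $q\ge1$ [G].

Choose $\alpha>0$ with $\mathbb P(\alpha\le K_e\le1/\alpha)\ge\alpha$. In this section $t$ ranges over a bounded interval. Constants depend only on that interval and on $d,q,\rho,\alpha$, and $\varepsilon>0$ is sufficiently small in terms of the same data.

### Perturbing the environment

Allow an extra value $K_e=\star$, meaning that $w_e=\infty$ regardless of $\eta$. An *$\varepsilon$-perturbation* of $\mathbb P$ is a product law $\mathbb P'$ under which each $\eta_x$ and each $K_e$ has a law within total variation distance $\varepsilon$ of its original law.

**Lemma 5.** *In any box, with any wiring, every increasing event $A$ and every $\varepsilon$-perturbation satisfy*
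$$\mathbb E'\phi_{e^tw}(A)\le\mathbb E\,\phi_{e^{t+C\varepsilon}w}(A).$$

*Proof.* Let $\mathbb P_u$, for $0\le u\le1$, be the product law whose marginals interpolate linearly from those of $\mathbb P'$ to those of $\mathbb P$. Put $f(u,t)=\mathbb E_u\phi_{e^tw}(A)$.

For an edge $e=xy$, let $\mathcal B_e$ consist of $e$ and all edges of the box joining $x$ or $y$ to a present site outside $\{x,y\}$. Let $\operatorname{Inf}_e$ be the probability of $A$ with all weights on $\mathcal B_e$ set to $\infty$, minus its probability with all of them set to $0$.

Changing one of $\eta_x,\eta_y,K_e$ affects only weights in $\mathcal B_e$. It therefore changes $\phi(A)$ by at most $\operatorname{Inf}_e$. Hence
$$|\partial_uf|\le3\varepsilon\sum_e\mathbb E_u\operatorname{Inf}_e.$$

Now condition on $\eta$ outside $\{x,y\}$ and on $K$ outside $\mathcal B_e$. This determines $\operatorname{Inf}_e$. With conditional probability at least $(\rho/2)^2(\alpha/2)^{4d}$, all values of $w$ on $\mathcal B_e$ lie in $[\alpha,1/\alpha]$. In that case the events $O_1$ and $O_0$, that $\mathcal B_e$ is entirely open or entirely closed, both have $\phi$-probability at least $c$.

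The functions $\sum_{e'\in\mathcal B_e}\omega_{e'}-1_{O_1}$ and $\sum_{e'\in\mathcal B_e}\omega_{e'}+1_{O_0}$ are increasing. So in that case FKG gives
$$2\sum_{e'\in\mathcal B_e}\operatorname{Cov}(1_A,\omega_{e'})\ge\operatorname{Cov}(1_A,1_{O_1})-\operatorname{Cov}(1_A,1_{O_0})\ge c\operatorname{Inf}_e.$$
The covariances on the left are always nonnegative, and each edge lies in at most $4d$ of the sets $\mathcal B_e$. Thus
$$\partial_tf=\sum_e\mathbb E_u\operatorname{Cov}(1_A,\omega_e)\ge c\sum_e\mathbb E_u\operatorname{Inf}_e.$$
For large $C$, the function $u\mapsto f(u,t+C\varepsilon u)$ is therefore nondecreasing. ∎

### Counting defects

Let $\mu\propto e^H$ and $\mu'\propto e^{H'}$ be laws on the subsets of a finite set. A *sequential coupling* reveals $\omega$ and $\omega'$ one coordinate at a time. The next coordinate may depend on everything revealed so far. Its two values are sampled monotonically from a common fresh uniform variable, each with its conditional probability given the revealed part of its own configuration.

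The marginals are $\mu$ and $\mu'$. At any stage, the continuation is a sequential coupling of the two conditional laws. We call the elements of $\omega\setminus\omega'$ *defects*.

**Lemma 6.** *Suppose that, for all $\omega,\omega'$,*
$$H(\omega\cap\omega')+H'(\omega\cup\omega')\ge H(\omega)+H'(\omega')+\varepsilon|\omega\setminus\omega'|-b.\tag{8}$$
*Then every sequential coupling satisfies $E|\omega\setminus\omega'|\le b/\varepsilon$.*

*Proof.* We adapt the entropy proof of the four functions theorem [GRST]. Write $\mathsf S$ for Shannon entropy and $\mathsf h$ for binary entropy. Let $p_i,p_i'$ be the conditional probabilities used at step $i$. The chain rule along the realized order gives
$$\mathsf S(\omega)=E\sum_i\mathsf h(p_i),\qquad\mathsf S(\omega')=E\sum_i\mathsf h(p_i').$$

Let $\pi$ be the law of $\zeta=\omega\cap\omega'$, and expand $-\log\pi(\zeta)$ by the chain rule along the same order. Given the past of the coupling, the next coordinate of $\zeta$ is Bernoulli with parameter $p_i\wedge p_i'$. The conditional mean of the $i$-th term is thus a cross-entropy, and is at least $\mathsf h(p_i\wedge p_i')$. The same argument applies to the union, with $p_i\vee p_i'$. Hence
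$$\mathsf S(\omega\cap\omega')+\mathsf S(\omega\cup\omega')\ge\mathsf S(\omega)+\mathsf S(\omega').$$

The Gibbs variational principle gives
$$\mathsf S(\omega\cap\omega')+EH(\omega\cap\omega')\le\mathsf S(\omega)+EH(\omega),$$
$$\mathsf S(\omega\cup\omega')+EH'(\omega\cup\omega')\le\mathsf S(\omega')+EH'(\omega').$$
Adding these and comparing with the expectation of (8) proves the claim. ∎

### Wiring a small set

Write $\phi^S_{m,v}$ for the measure on $\Lambda_m$ in which $S$ and $\partial\Lambda_m$ are wired separately.

**Lemma 7.** *For $1\le n\le m$, $S\subset\Lambda_{m-n}$ and any integer $j\ge0$,*
$$\mathbb E\,\phi^S_{m,e^tw}(S\leftrightarrow\partial\Lambda_m)\le|S|\Big(C\varepsilon^{-1}e^{-c\varepsilon j}+\varepsilon^{-j}\theta_n(t+C\varepsilon)\Big).\tag{9}$$

*Proof.* Fix the environment and contract $\partial\Lambda_m$ to a single vertex $\partial$. We couple
$$\omega\sim\phi^S_{m,e^tw},\qquad\omega'\sim\phi_{m,e^{t+\varepsilon}w}.$$
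Edges of weight $0$ or $\infty$ agree in the two configurations, and are omitted when applying Lemma 6.

We first record when (8) holds. Consider two random-cluster models on the same graph. Suppose the second has weights $e^\varepsilon$ times those of the first, and the first has extra wiring involving at most $r$ vertices. The cluster count $k$ of the second is supermodular, and that of the first lies between $k-r$ and $k$. So (8) holds with $b=r\log q$. The expected number of defects is then at most $\kappa r$, where $\kappa=(1+\log q)/\varepsilon$.

Let $B_j$ be the set of vertices reachable from $S$ by a path with at most $j$ edges closed in $\omega'$. At stage $j$, reveal all remaining edges with an endpoint in $B_j$. This can be done sequentially: start from $S$ if $j=0$, or from $B_{j-1}$ and its neighbours otherwise, and explore the $\omega'$-clusters of these vertices.

Let $\mathsf d_j$ be the number of defects revealed at stage $j$, and put $T_j=\sum_{i\ge j}E\mathsf d_i$. By the observation above, $T_0\le\kappa|S|$.

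Every edge leaving $B_j$ is closed in $\omega'$ and is revealed at stage $j$. After this stage, $\omega'$ therefore induces no wiring on the remaining graph. The wiring induced by $\omega$ involves only the outer endpoints of $\omega$-open edges leaving $B_j$, and there are at most $\mathsf d_j$ of these. Applying the observation conditionally gives
$$T_{j+1}\le\kappa E\mathsf d_j=\kappa(T_j-T_{j+1}).$$
Consequently
$$T_j\le\kappa|S|\Big(\frac{\kappa}{1+\kappa}\Big)^j\le C|S|\varepsilon^{-1}e^{-c\varepsilon j}.\tag{10}$$
If $\mathsf d_j=0$ and $\partial\notin B_j$, then $S$ is not connected to $\partial$ in $\omega$. Thus
$$\phi^S_{m,e^tw}(S\leftrightarrow\partial\Lambda_m)\le T_j+P(\partial\in B_j).$$

Finally, mark each edge $\star$ independently with probability $\varepsilon$. The resulting random-cluster measure dominates the union of $\omega'$ and the marked edges. Given $\omega'$ with $\partial\in B_j$, this union joins $S$ to $\partial$ with probability at least $\varepsilon^j$. Averaging over the environment and using Lemma 5,
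$$\varepsilon^j\,\mathbb EP(\partial\in B_j)\le\mathbb E\,\phi_{m,e^{t+C\varepsilon}w}(S\leftrightarrow\partial\Lambda_m)\le|S|\,\theta_n(t+C\varepsilon).$$
The last step is a union bound over $x\in S$, with the boundary of $x+\Lambda_n$ wired. ∎

## 4. Proof of Theorem 1

We may assume that $K_e\in[0,M]\cup\{\infty\}$ for some finite $M$. Indeed, replace all values in $(M,\infty)$ by $M$, and denote the resulting probabilities by $\theta_n^M$. This preserves the hypothesis $\theta(t_0)=0$. The original law is an $\varepsilon_M$-perturbation of the truncated one, with $\varepsilon_M\to0$. Lemma 5 gives $\theta_n(t)\le\theta_n^M(t+C\varepsilon_M)$, with $C$ independent of large $M$.

From now on, constants may depend on $M$.

**Proposition 8.** *For $t$ in a bounded interval, there are $C,L_*$ such that for all $L\ge L_*$, $n\ge1$ and $N\ge n\exp(L^{9/10})$,*
$$\theta_n(t+CL^{-1/14})\le e^{-L}\quad\Longrightarrow\quad\theta_N(t)\le e^{-2L}.$$

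*Proof.* Put $\varepsilon=L^{-1/14}$ and $\delta=\varepsilon^2$. Assume the hypothesis, and suppose that $\theta_N(t)>e^{-2L}$.

**Encoding.** We generate the environment and the configuration in $\Lambda_N$ from independent uniform variables $U_x,U_e,U'_e$. Set $\eta_x=1\{U_x\ge1-\rho\}$. Let $K_e$ be the nondecreasing quantile function of its law evaluated at $U_e$, with value $\infty$ at $1$.

Then sample the edges in a fixed order, as in [DRT]. Let $\pi_e$ be the probability that $e$ is closed when the earlier edges are given weights $0$ or $\infty$ according to their sampled states. Declare $e$ closed exactly when $U'_e<\pi_e$.

The output is increasing in every coordinate. The inputs producing $\{0\leftrightarrow\partial\Lambda_N\}$ therefore form an increasing Borel set of volume $\theta_N(t)$.

Apply Theorem 4 and (7) to a compact subset of volume at least $e^{-2L}$. We obtain a set $F$ with $|F|\le\exp(CL^{6/7})$. Define $U_i^*=1$ for $i\in F\cup W$, and $U_i^*=(U_i+\varepsilon)\wedge1$ otherwise. The configuration generated by $U^*$ joins $0$ to $\partial\Lambda_N$ with probability at least
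$$\varepsilon^{2\delta L}\ge\exp(-L^{9/10}).\tag{11}$$

**Interpreting the modified inputs.** Call an edge *special* if it, or one of its endpoints, carries a coordinate in $F$. Let $S_0$ consist of $0$ and all endpoints of special edges. Then $|S_0|\le\exp(CL^{6/7})$.

Give the special edges weight $\infty$. This can only increase the output, and it makes the coordinates in $F$ irrelevant. The other environment variables generated by $U^*$ are independent, and each is within total variation distance $2\varepsilon$ of its original law.

Every weight is either infinite or at most $e^tM$. So each $\pi_e$ is either zero or bounded below by a positive constant. Given the environment and the earlier edges, a non-special edge is therefore closed with probability
$$(1-\varepsilon)(\pi_e-\varepsilon)_+\ge(1-C\varepsilon)\pi_e.$$
By sequential comparison, the output is dominated by that of the sampler with unshifted variables $U'_e$ in which each edge is independently forced open with probability $C\varepsilon$. Giving the forced edges weight $\infty$ from the outset increases the output again.

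Thus the output is dominated by an averaged random-cluster measure in which special edges have infinite weight and the environment is otherwise a $C\varepsilon$-perturbation of $\mathbb P$.

**An empty annulus.** For large $L$ we have $N\ge n|S_0|$. So there is $r\ge0$ such that $m=r+n\le N$ and $\Lambda_m\setminus\Lambda_r$ contains no point of $S_0$. Let $S=S_0\cap\Lambda_r$.

Every special edge of $\Lambda_m$ has both endpoints in $S$. The connection in (11) implies $S\leftrightarrow\partial\Lambda_m$, and wiring $S$ and $\partial\Lambda_m$ increases the probability of that event. After this wiring, the weights of the special edges are irrelevant. Lemma 5 now gives
$$\exp(-L^{9/10})\le\mathbb E\,\phi^S_{m,e^{t+C\varepsilon}w}(S\leftrightarrow\partial\Lambda_m).$$

Apply Lemma 7 with $j=\lfloor L/\log L\rfloor$, so that $\varepsilon^{-j}\le e^{L/14}$. Choose the constant in the proposition to cover all the shifts of $t$. We obtain
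$$\exp(-L^{9/10})\le\exp(CL^{6/7})\Big(CL^{1/14}e^{-cL^{13/14}/\log L}+e^{-13L/14}\Big).$$
Since $6/7<9/10<13/14$, this is false for large $L$. ∎

**Iteration.** Fix $t<t_0$, and use Proposition 8 on $[t,t_0]$. Put $L_i=2^iL_0$, where $L_0\ge L_*$ is so large that
$$C\sum_{i\ge0}L_i^{-1/14}<t_0-t.$$
Since $\theta(t_0)=0$, there is $n_0$ with $\theta_{n_0}(t_0)\le e^{-L_0}$. Define
$$t_{i+1}=t_i-CL_i^{-1/14},\qquad n_{i+1}=n_i\lceil\exp(L_i^{9/10})\rceil.$$
By induction, $\theta_{n_i}(t)\le\theta_{n_i}(t_i)\le e^{-L_i}$. On the other hand, $\log n_i\le\log n_0+CL_i^{9/10}$. Hence
$$\liminf_{n\to\infty}|\Lambda_n|\,\theta_n(t)=0.\tag{12}$$

**Exponential decay.** The remaining step is standard. Fix $n$, and call $z\in\mathbb Z^d$ *bad* if some $x\in nz+\Lambda_n$ is connected to $x+\partial\Lambda_n$.

Consider disjoint boxes $nz+\Lambda_{2n}$ inside $\Lambda_N$. The quenched probability that all the corresponding $z$ are bad is at most the product of the wired probabilities in the individual boxes. These factors are independent under $\mathbb P$, and each has mean at most $|\Lambda_n|\theta_n(t)$.

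A connection from $0$ to $\partial\Lambda_N$ produces a self-avoiding path of bad sites from $0$, with $\ell=\lfloor N/n\rfloor-5$ steps, whose boxes lie in $\Lambda_N$. Such a path contains at least $\ell/9^d$ sites with disjoint boxes. Whenever $|\Lambda_n|\theta_n(t)\le1$, it follows that
$$\theta_N(t)\le(2d)^\ell\big(|\Lambda_n|\theta_n(t)\big)^{\ell/9^d}.$$
By (12), we can choose $n$ so that this is at most $e^{-\ell}$. This proves Theorem 1. ∎

## 5. Proof of Theorem 3

Fix $\lambda_-$ and write $\lambda_+=e^t$. In a box $\Lambda$, allow each site to be absent, present, or *pinned* to $+$. Let $\omega$ be the set of $+$ sites in $\Lambda$, including the pinned ones. Write $\overline X$ for a set $X$ together with its neighbours.

Summing over the minus spins gives $\omega$ a weight proportional to $e^{t|\omega|+G(\omega)}$, where
$$G(\omega)=-\big|\eta\cap\Lambda\cap\overline{\omega\cup\Lambda^c}\big|\log(1+\lambda_-).$$
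The function $G$ is supermodular, has interaction range two, and changes by at most a constant when one site changes.

At a present unpinned site $y$, the conditional odds of $+$ are $e^t(1+\lambda_-)^{-m_y}$. Here $m_y\le2d+1$ counts the sites of $\eta\cap\Lambda\cap\overline{\{y\}}$ that are neither equal nor adjacent to a $+$ site other than $y$. This formula and Holley's inequality give three facts:

- These conditional probabilities are bounded away from $0$ and $1$.
- The law is increasing in $t$ and in the conditioned values of $\omega$.
- Among all states of a given site, "pinned" gives the largest law, and "present and conditioned not to be $+$" gives the smallest.

The model is not monotone in $\eta$, but Theorem 4 does not require monotonicity. We check the three model-dependent steps of the preceding proof.

**Perturbing the environment.** Let $\operatorname{Inf}_x$ be the difference between the probabilities of an increasing event $A$ in the two extreme states of $x$. It does not depend on the state of $x$, and it bounds the effect of changing that state. If $x$ is present and unpinned, then
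$$\operatorname{Cov}(1_A,\omega_x)=\operatorname{Var}(\omega_x)\operatorname{Inf}_x\ge c\operatorname{Inf}_x.$$
The interpolation in Lemma 5 therefore proves that lemma here, with pinning in place of both $\star$ and wiring.

**Pinning a small set.** Let $S\subset\Lambda_{m-n-2j-1}$. In $\Lambda_m$, sequentially couple $\omega$, at parameter $t$ with $S$ pinned, to $\omega'$, at parameter $t+\varepsilon$ without this pinning. Stage $0$ reveals $S$. Stage $i\ge1$ reveals the sites at graph distance $2i-1$ or $2i$ from $S$.

Let $\tau,\tau'$ be the configurations revealed at stage $i$. Since $G$ has range two, the remaining log-weights are, up to constants,
$$H(\omega)=t|\omega|+G(\omega\cup\tau),\qquad H'(\omega)=(t+\varepsilon)|\omega|+G(\omega\cup\tau').$$
Replacing $\tau$ by $\tau\cap\tau'$ changes $H$ by at most $C|\tau\setminus\tau'|$. After this replacement, supermodularity gives (8) with $b=0$. Hence (8) holds for $H,H'$ with $b=C\mathsf d_i$.

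Since $\mathsf d_0\le|S|$, the argument for (10) bounds the expected number of defects after stage $j$ by $C|S|\varepsilon^{-1}e^{-c\varepsilon j}$.

If there are no such defects, an $\omega$-path from $S$ to $\partial\Lambda_m$ ends with an $\omega'$-path starting at distance $2j+1$ from $S$. There are at most $|S|(4j+3)^d$ possible starting points, all in $\Lambda_{m-n}$. So (9) holds with $\vartheta_n$ in place of $\theta_n$ and $(4j+3)^d$ in place of $\varepsilon^{-j}$.

**Encoding.** Use a variable $U_x$ for $\eta_x$ and a variable $U'_x$ for sequential sampling. An absent site that is forced to be $+$ is treated as pinned. Apply (7), and pin every site that has a coordinate in $F\cup W$ or satisfies $|U_x-(1-\rho)|\le\varepsilon$. Increase each remaining $U'_x$ by $\varepsilon$.

The output dominates the output of every input $y$ allowed in (7). As before, the shift of $U'_x$ is dominated by independent pinning with probability $C\varepsilon$. The result is a $C\varepsilon$-perturbation of the environment, with a deterministic set $S_0\ni0$ pinned and $|S_0|\le\exp(CL^{6/7})$.

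Take $j=\lfloor L/\log L\rfloor$. For large $L$, the condition $N\ge n\exp(L^{9/10})$ leaves room for an annulus of width $n+2j+1$ avoiding $S_0$, and $(4j+3)^d\le e^{L/14}$. This proves Proposition 8 for $\vartheta_n$. The iteration and the final box argument are unchanged, so $\vartheta_n$ decays exponentially for $\lambda_+<\lambda_c(\lambda_-)$.

**The symmetric model.** Write $\mu_n^\pm$ for the measures with $\pm$ boundary conditions, and give absent sites spin $0$. Flipping clusters of nonzero spins that avoid $\partial\Lambda_n$ shows that
$$\mu_n^+(\sigma_y)=-\mu_n^-(\sigma_y)=\mu_n^+(y\leftrightarrow\partial\Lambda_n).$$
If $\lambda>\lambda_c(\lambda)$, the limiting plus and minus states therefore differ with positive probability. By ergodicity they differ almost surely.

Suppose instead that $\lambda<\lambda_c(\lambda)$. The ratio $R(\eta')$ is the expectation, in the model on $\eta'\setminus\{0\}$, of a bounded function of the spins neighbouring $0$. If $\eta'=\eta$ on $\Lambda_n$, the restriction of that model to $\Lambda_n$ lies stochastically between $\mu^-_{n,\eta\setminus\{0\}}$ and $\mu^+_{n,\eta\setminus\{0\}}$. Monotone coupling gives
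$$\operatorname{osc}_n(\eta)\le C\sum_{y\sim0}\mu^+_{n,\eta\setminus\{0\}}(y\leftrightarrow\partial\Lambda_n).$$
The mean of the right side is at most $C\vartheta_{n-1}/(1-\rho)$. ∎

## 6. Proof of Corollary 2

**(a)** Choose $\beta<\beta'<\beta_c$. By convexity,
$$e^{\beta J}-1\le(\beta/\beta')(e^{\beta'J}-1).\tag{13}$$
Apply Theorem 1 with $K_e=e^{\beta'\xi_e}-1$ and $t_0=0$. The statements about spins follow from the Edwards–Sokal coupling.

**(b)** We follow Lebowitz [L]. In a box with free boundary conditions and any uniform field $h$, the FKG and GHS inequalities give
$$0\le\operatorname{Cov}_h(\sigma_x,\sigma_y)\le\langle\sigma_x\sigma_y\rangle_{h=0}.$$
By (a), the mean of the right side is at most $Ce^{-c|x-y|}$. This is uniform in the box and locally uniform in $\beta<\beta_c$.

Write $\sigma_X=\prod_{x\in X}\sigma_x$. Both functions $\sum_{x\in X}\sigma_x\pm\sigma_X$ are increasing, so FKG gives
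$$|\operatorname{Cov}_h(\sigma_X,\sigma_Y)|\le\sum_{x\in X,\,y\in Y}\operatorname{Cov}_h(\sigma_x,\sigma_y).\tag{14}$$

A derivative of order $k$ of $\log Z$ is a sum, with bounded coefficients, of joint cumulants of $k$ site or edge observables. Suppose their supports have total diameter $r>k$. They can then be split into two groups at distance at least $r/k-1$.

The cumulant is a polynomial in the moments, and it vanishes if all moments factor between the two groups. By (14), its mean absolute value is at most $C_ke^{-cr/k}$. This is summable over the positions of $k-1$ of the observables.

Every derivative of $|\Lambda_n|^{-1}\mathbb E\log Z$ is therefore locally bounded, uniformly in $n$. By the Arzelà–Ascoli theorem, the limit is $C^\infty$.

**(c)** Sum over the edges at $0$ in the random-cluster expansion. This expresses $R(\eta')$ as the random-cluster expectation on $\eta'\setminus\{0\}$ of a bounded function of the connections among the neighbours of $0$.

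Couple this measure monotonically with the wired measure on $\Lambda_n$ in the environment $\eta\setminus\{0\}$, exploring the wired boundary cluster first. Off that cluster, the two conditional laws coincide. The values of the function can thus be made equal unless a neighbour of $0$ belongs to that cluster. By (a), this event has exponentially small averaged probability. The bound is uniform in $\eta'$ outside $\Lambda_n$, which proves (c).

**(d)** The averaged free and wired infinite-volume measures agree for all but countably many inverse temperatures [W]. Choose $\beta'\in(\beta_c,\beta)$ at which they agree.

The averaged measure at $\beta'$ is invariant under the lattice symmetries. It is positively associated, by the FKG and Harris inequalities. It has finite energy, because $\mathbb P(0<J_e<\infty)>0$ and changing $J_e$ multiplies the law of the other edges by a density between $1/q$ and $q$. The existence of an infinite open cluster, or of an infinite dual cluster, has probability $0$ or $1$. This holds because the quenched free measure is tail trivial and the environment is ergodic.

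For a measure with these properties, the Burton–Keane theorem and Zhang's argument exclude the coexistence of infinite open and dual clusters [G, Chapters 5 and 6]. There is an infinite open cluster at $\beta'$, so there is no infinite dual cluster.

The dual of the free measure is the wired measure with i.i.d. weights $q/(e^{\beta'J_e}-1)\in(0,\infty]$. By the convexity inequality in (13), passing from $\beta'$ to $\beta$ multiplies the finite dual weights by at most $\beta'/\beta$. Theorem 1 gives exponential decay for the dual model at $\beta$.

Now consider the rectangle. For an edge $e$ on its horizontal midline, let $r(e)$ be its distance to the boundary. Let $A_e$ be the increasing event that no dual top-to-bottom crossing uses the edge dual to $e$. Its averaged probability is at least $\max\{c,1-Ce^{-cr(e)}\}$.

The sum $\sum_ee^{-cr(e)}$ is bounded uniformly in $N$. By positive association, all the events $A_e$ therefore occur with probability bounded away from zero. On their intersection there is an open lengthwise crossing.

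Finally, suppose $\beta_{\rm sd}\ne\beta_c$. By (a), the dual bound just proved, and self-duality, both primal and dual connections decay exponentially at $\beta_{\rm sd}$. This is impossible, since every large square has an open horizontal crossing or a dual vertical crossing. ∎
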